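\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[height=22cm, width=16.5cm, hmarginratio={1:1}]{geometry}
\usepackage{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Bp}{\mathbb{B}_+}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\tY}{\widetilde{Y}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}
\title[GW invariants of varieties of general type]{Gromov--Witten invariants of varieties of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

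\begin{abstract}
We prove that the descendant Gromov--Witten invariants of a smooth projective threefold of general type, in all genera and all degrees, are determined by those of a point and of finitely many smooth curves. In higher dimension, the invariants of a variety of general type are determined by those of finitely many varieties of smaller dimension and by finitely many invariants of genus zero. Both results come from a reduction formula which holds for every big divisor on every smooth projective variety. The formula also shows that, modulo varieties of smaller dimension, all Gromov--Witten invariants are determined by those in movable curve classes.
\end{abstract}

\maketitle

\section{Introduction}\label{section1}

Let $X$ be a connected smooth complex projective variety of dimension~$D$. Cohomology is taken with rational coefficients, and curve classes lie in $H_2(X,\mathbb{Z})/{\rm torsion}$. The zero class counts as effective, and for effective classes we write $\beta'\le\beta$ if $\beta-\beta'$ is effective. Only finitely many effective classes lie below a given one. For a product of insertions $\A=\tau_{k_1}(\gamma_1)\cdots\tau_{k_n}(\gamma_n)$ with $\gamma_i\in H^*(X)$, the {\it Gromov--Witten (GW) invariant} of genus~$g$ and class~$\beta$ is
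\begin{equation}
\langle \A\rangle^X_{g,\beta}=\int_{[\Mb_{g,n}(X,\beta)]^{\rm virt}}\prod_{i=1}^n\psi_i^{k_i}\,\ev_i^*(\gamma_i).
\end{equation}
Odd classes are allowed, with the usual sign rule. The virtual class has complex dimension $v(g,\beta)+n$, where
\begin{equation}\label{vdim}
v(g,\beta)=(1-g)(D-3)-K_X\cdot\beta .
\end{equation}
When $v(g,\beta)=0$ we denote the invariant without insertions by $N_{g,\beta}$.

In {\bf\textit{degree zero}} the virtual class is the Euler class of $\mathbb{E}^\vee\boxtimes T_X$ on $\Mb_{g,n}\times X$, where $\mathbb{E}$ is the Hodge bundle. The invariants are therefore combinations of Hodge integrals, which can be computed~\cite{Fa}, and of intersection numbers on~$X$; see~\cite{GP}. Closed formulas for their generating series are given in~\cite{DLYZ} for threefolds and by Yang~\cite{Y} for curves.

In {\bf\textit{positive degree}} there is no such general description, but for curves the answer is known.

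\begin{known}[Kontsevich~\cite{Ko}, Okounkov--Pandharipande~\cite{OP1,OP2}]\label{thmA}
There is an algorithm which computes all descendant GW invariants of a point and of a smooth projective curve, including those with odd insertions.
\end{known}

If $X$ is a threefold with ample canonical class, then $v(g,\beta)<0$ for $\beta\neq0$, so the degree zero invariants are the whole theory. It is natural to ask what remains of this for an arbitrary variety of general type. The dimension count is of little help. As soon as $X$ contains a $K_X$-negative curve, adding a large multiple of it to any class makes \eqref{vdim} positive, and the corresponding stable maps run all over~$X$. One cannot pass to a smooth minimal model, because in general there is none. The goal of this paper is to answer the question.

We need some terminology. The {\it classical data} of a finite diagram of smooth projective varieties consist of their cohomology rings, fundamental classes, Chern classes and semigroups of effective curve classes, together with the maps induced by the arrows. Our arrows will be closed embeddings, blow-ups with smooth centres, and projections of projective bundles. As in~\cite{Fan,MP}, we say that some invariants are {\it determined by} others if there is an algorithm, using only classical data, which writes the former as polynomials in the latter. In particular degree zero invariants are determined by classical data alone.

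For a $\QQ$-divisor $L$ on $X$, the {\it augmented base locus} $\Bp(L)$ is the stable base locus of $L-A$, where $A$ is any sufficiently small ample $\QQ$-divisor~\cite{ELMNP}. It is a proper closed subset exactly when $L$ is big. Our main tool is the following reduction formula, in which nothing is assumed about~$K_X$.

\begin{theorem}\label{thm1}
Let $L$ be a big $\QQ$-divisor on a smooth projective variety~$X$ of dimension~$D$. There are finitely many smooth projective varieties $S_1,\dots,S_t$, each of which either has dimension at most $D-2$ or is birational to a divisorial component of~$\Bp(L)$, with the following property. Every GW invariant of $X$ with $L\cdot\beta\le0$ is a finite sum
\begin{equation}\label{main}
\langle \A\rangle^X_{g,\beta}=\sum C\,\langle \A_1\rangle^X_{g_1,\beta_1}\cdots\langle \A_r\rangle^X_{g_r,\beta_r},
\end{equation}
where in each term $r\ge0$ and
\begin{itemize}
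\item[1)] $L\cdot\beta_j>0$ for all $j$, and $g_1+\dots+g_r\le g$;
\item[2)] $\beta-\beta_1-\dots-\beta_r$ is the class of an effective $1$-cycle supported in~$\Bp(L)$;
\item[3)] the coefficient $C$ is determined by the GW invariants of $S_1,\dots,S_t$.
\end{itemize}
\end{theorem}

The varieties $S_i$ are obtained from a resolution of the base ideal of a single linear system. They do not depend on $g$, $\beta$ or~$\A$. Taking $L$ close to $K_X$ gives our main result.

\begin{theorem}\label{thm2}
Let $X$ be a smooth projective variety of general type of dimension~$D$.
\begin{itemize}
\item[1)] If $D=3$, all GW invariants of $X$ are determined by those of a point and of finitely many smooth curves. By Theorem~\ref{thmA} they can therefore be computed, in all genera and degrees, from the classical data of one finite diagram.
\item[2)] If $D\ge4$, all GW invariants of $X$ are determined by finitely many genus zero invariants of $X$ and by the GW invariants of finitely many varieties, each of dimension at most $D-2$ or uniruled of dimension $D-1$.
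\end{itemize}
\end{theorem}

An effective class $\beta$ is called {\it movable} if $Z\cdot\beta\ge0$ for every effective divisor~$Z$. By~\cite{BDPP} this means that $\beta$ lies in the closed cone spanned by the covering families of curves. Letting $L$ vary, we find that the invariants of any~$X$ are determined by those in movable classes and by varieties of smaller dimension (Corollary~\ref{cor1}). When $X$ is not uniruled, very little is left.

\begin{theorem}\label{thm3}
Let $X$ be a smooth projective variety of dimension $D$ which is not uniruled.
\begin{itemize}
\item[1)] If $D=3$, all GW invariants of $X$ are determined by the GW invariants of a point and of curves, and by the numbers $N_{g,\beta}$ with $\beta\ne0$ movable and $K_X\cdot\beta=0$.
\item[2)] If $D\ge4$, they are determined by the GW invariants of varieties of dimension at most $D-2$ and of uniruled varieties of dimension $D-1$, by the numbers $N_{1,\beta}$ with $\beta\neq0$ movable and $K_X\cdot\beta=0$, and by the genus zero invariants with $0\le K_X\cdot\beta\le D-3$.
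\end{itemize}
In both cases, finitely many auxiliary varieties suffice for all classes below a given one.
\end{theorem}

These theorems give recursions rather than closed formulas. They do not compute the invariants in movable classes, and so they say nothing about the quintic threefold, for instance.

The idea of the proof is as follows. If $Z$ is a smooth divisor and $Z\cdot\beta<0$, there are no stable maps of class $\beta$ relative to~$Z$. In the degeneration formula for the normal cone of~$Z$ the leading term is then absent, and the formula becomes a recursion in~$\beta$. The divisors available on $X$ are singular, so we resolve the base ideal of a multiple of $L-A$. Every lift of $\beta$ to the resolution is negative on some component of the fixed divisor. We run the recursion there until the image of the class in~$X$ drops, and then return to~$X$. The minimal model program enters only through the uniruledness of base loci of adjoint divisors. No classification of singularities or flips is used, and no GW theory of singular varieties.

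The closest earlier work is the following. Maulik and Pandharipande~\cite{MP} inverted the degeneration formula for a smooth divisor, and used this to compute the invariants of hypersurfaces by degenerating them. Hu, Li and Ruan~\cite{HLR} extended the inversion to blow-ups, and Fan~\cite{Fan} deduced that the invariants of a blow-up are determined by those of the variety and the centre. Lemmas \ref{lem1} and~\ref{lem2} below are a form of their correspondence; we give proofs because we must keep track of curve classes. Maulik and Ranganathan~\cite{MR} treat normal crossings degenerations in the same spirit. For surfaces with a holomorphic $2$-form, Lee--Parker~\cite{LP} and Kiem--Li~\cite{KL} localize the invariants to a canonical divisor by a different mechanism. Li and Ruan~\cite{LR} studied flops of smooth threefolds, and Tian~\cite{Ti} combined the threefold minimal model program with~\cite{HLR} to prove non-vanishing results in genus zero. To our knowledge, the GW theory of an arbitrary threefold of general type had not been determined before.

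Section~\ref{section2} recalls the degeneration to the normal cone. Theorem~\ref{thm1} is proved in Section~\ref{section3}. In Section~\ref{section4} we deduce Theorems \ref{thm2} and~\ref{thm3} and give further applications.

\section{Degeneration to the normal cone}\label{section2}

Let $Y$ be a smooth projective variety and $\iota:S\hookrightarrow Y$ a connected smooth subvariety of codimension $c\ge1$, with normal bundle~$N$. Let $\sigma:\tY\to Y$ be the blow-up along~$S$, with exceptional divisor $E=\PP(N)$. If $c=1$, then $\tY=Y$ and $E=S$. Put $P=\PP(N\oplus\OO)$, with projection $p:P\to S$. It contains $E$ as the divisor at infinity, and the zero section $s:S\to P$ is disjoint from~$E$. The blow-up of $Y\times\mathbb{A}^1$ along $S\times0$ degenerates $Y$ to $\tY\cup_EP$.

We record conditions along $E$ by elements of
\begin{equation}
W=\bigoplus_{m\ge1}H^*(E)\,e_m .
\end{equation}
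The element $\varepsilon e_m$ stands for a relative marked point with contact order $m$ and insertion~$\varepsilon$. Relative points are ordered, and all domain curves are connected.

\begin{known}[Fan~\cite{Fan}, Maulik--Pandharipande~\cite{MP}]\label{thmB}
For a vector bundle $N$ on a smooth projective variety~$S$, the GW invariants of $\PP(N)$ and the relative GW invariants of $(\PP(N\oplus\OO),\PP(N))$ are determined by the GW invariants of~$S$ and the Chern classes of~$N$.
\end{known}

The absolute statement is the algorithm of~\cite{Fan}. The relative one follows from it and from \cite[Theorem~2]{MP}, which determines the relative theory of a smooth pair from the absolute theories of the variety and the divisor.

We use the degeneration formula in its graph form; cf.~\cite{KLR}.

\begin{known}[Li--Ruan~\cite{LR}, J.~Li~\cite{Li}]\label{thmC}
For $\A=\prod_{i=1}^n\tau_{a_i}(\gamma_i)$ with $\gamma_i\in H^*(Y)$, and for $\delta_j\in H^*(S)$,
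\begin{equation}\label{deg}
\Bigl\langle \A\prod_{j=1}^{\ell}\tau_{k_j}(\iota_*\delta_j)\Bigr\rangle^Y_{g,\beta}
=\sum_\Gamma\frac{\prod_e m_e}{|{\rm Aut}\,\Gamma|}\prod_v I_v .
\end{equation}
The sum is finite and runs over connected bipartite graphs $\Gamma$ with the following decorations.
\begin{itemize}
\item[1)] Each vertex $v$ is \emph{inner}, with target $(\tY,E)$, or \emph{outer}, with target $(P,E)$. It has a genus $g_v$ and an effective class~$\beta_v$. We have $\sum g_v+b_1(\Gamma)=g$, and the images of the $\beta_v$ in $Y$ add up to~$\beta$.
\item[2)] Each edge $e$ has a weight $m_e\ge1$, and the weights at $v$ add up to $E\cdot\beta_v$.
\item[3)] The $i$th marking of $\A$ lies on an inner vertex, with insertion $\tau_{a_i}(\sigma^*\gamma_i)$, or on an outer vertex, with insertion $\tau_{a_i}(p^*\iota^*\gamma_i)$. The last $\ell$ markings lie on outer vertices, with insertions $\tau_{k_j}(s_*\delta_j)$.
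\end{itemize}
The factor $I_v$ is the relative invariant with these data, and the factors are contracted along each edge with the class of the diagonal of~$E$.
\end{known}

Here $\gamma_i$ is extended to the total space by pull-back from~$Y$, and $\iota_*\delta_j$ by push-forward from the strict transform of $S\times\mathbb{A}^1$.

Finally, we need one explicit integral. Let $\xi$ be the hyperplane class of $\PP^{c-1}$. By \cite[Section~7]{HLR}, for $m\ge1$ and $0\le i\le c-1$,
\begin{equation}\label{hlr}
\bigl\langle\tau_{cm-1-i}({\rm pt})\,\big|\,\xi^ie_m\bigr\rangle^{\PP^c,\,\PP^{c-1}}_{0,m}=\frac{m^i}{(m!)^c}.
\end{equation}
Only the non-vanishing of these numbers will matter.

\section{Proof of Theorem~\ref{thm1}}\label{section3}

Fix $X$ and a closed subset $B\subset X$. Let $\Sigma$ be the semigroup of classes of effective $1$-cycles supported in~$B$, including~$0$. A {\it model} is a variety obtained from $X$ by finitely many blow-ups whose centres are smooth, connected and lie over~$B$. In this section $Y$ is a model, $S\subset Y$ lies over~$B$, and we use the notation of Section~\ref{section2}. Thus $\tY$ is again a model.

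For an absolute or relative invariant $I$ of a model, let $g(I)$ be its genus and $\beta(I)$ the image of its curve class in~$X$. We say that $I$ {\it reduces to} a set $\mathcal{I}$ of such invariants if it is a finite sum
\begin{equation}\label{red}
I=\sum C\,I_1\cdots I_r,\qquad I_j\in\mathcal{I},\qquad \sum_j g(I_j)\le g(I),\qquad \beta(I)-\sum_j\beta(I_j)\in\Sigma ,
\end{equation}
where $r\ge0$ and the coefficients $C$ are determined by the GW invariants of the subvarieties $S$ along which we degenerate. This relation is transitive, because $\Sigma$ is a semigroup. An absolute invariant of class zero reduces to the empty set. Formula~\eqref{deg} reduces its left-hand side to the invariants at the inner vertices: the outer factors are covered by Theorem~\ref{thmB}, and their classes map to~$\Sigma$.

We will often use the following observation:
\begin{equation}\label{nonzero}
\text{if $\beta\ne0$ in \eqref{deg}, then $\sigma_*\beta_v\ne0$ for every inner vertex $v$.}
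\end{equation}
Indeed, $E$ is negative on every curve contracted by~$\sigma$, while $E\cdot\beta_v\ge0$. So $\sigma_*\beta_v=0$ implies $\beta_v=0$. Then $v$ has no edges, hence it is the only vertex, and $\beta=0$.

Call an outer vertex a {\it leaf} if it has genus zero, one edge, and $p_*\beta_v=0$. If its edge has weight~$m$, its class is $m$ times the class of a line in a fibre of~$p$. Let $M_{n,m}$ be the moduli space of relative maps attached to a leaf with $n$ markings. Its virtual dimension is $\dim E+cm+n-1$. Push forward its insertions by the evaluation map $\ev_E$ at the relative point, multiply by $m\,e_m$, and sum over~$m$. The result is the element of $W$ which the leaf contributes to the adjacent inner vertex. The sum over $m$ is finite for dimension reasons.

An unmarked leaf contributes a class of codimension $1-cm$ on~$E$. Its contribution is therefore
\begin{equation}
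w_0=e_1\quad(c=1),\qquad w_0=0\quad(c\ge2),
\end{equation}
where for $c=1$ we used $M_{0,1}\cong S$. The leaves with one marking define a map $\Phi:H^*(S)[z]\to W$,
\begin{equation}
\Phi(\delta z^k)=\sum_{m\ge1}m\,(\ev_E)_*\bigl(\psi^k\,\ev^*(s_*\delta)\cap[M_{1,m}]^{\rm virt}\bigr)\,e_m .
\end{equation}

\begin{lemma}\label{lem1}
The map $\Phi$ is bijective.
\end{lemma}

\begin{proof}
The two evaluation maps of $M_{1,m}$ have the same composition with the projection to~$S$. Hence $\Phi$ is $H^*(S)$-linear. Give $z$ degree~$2$ and $e_m$ degree $2c(m-1)$. The coefficient of $e_m$ in $\Phi(z^k)$ has complex codimension $k-c(m-1)$, so $\Phi$ preserves degrees.

Let $\xi$ be the relative hyperplane class of~$E$. For $k=c(m-1)+j$ with $0\le j<c$, put $b_k=\xi^je_m$. The elements $b_0,b_1,\dots$ form a basis of $W$ over $H^*(S)$, and $b_k$ has degree~$2k$. The coefficient of $b_k$ in $\Phi(z^k)$ is thus a number, and can be computed on a fibre of~$p$. In genus zero the virtual class restricts there to that of $(\PP^c,\PP^{c-1})$. By \eqref{hlr} with $i=c-1-j$,
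\[
\Phi(z^k)\in\frac{m^{c-j}}{(m!)^c}\,b_k+\sum_{i<k}H^{2(k-i)}(S)\,b_i .
\]
So $\Phi$ is triangular with non-zero diagonal entries.
\end{proof}

Let $\beta\ne0$ be an effective class on~$Y$, let $\A$ be a product of insertions from~$Y$, and let $w_j\in H^*(E)e_{m_j}$. There is at most one class $\tilde\beta$ on $\tY$ with $\sigma_*\tilde\beta=\beta$ and $E\cdot\tilde\beta=\sum m_j$. Put
\begin{equation}
R_{g,\beta}(\A\,|\,w_1,\dots,w_\ell)=\langle\sigma^*\A\,|\,w_1,\dots,w_\ell\rangle^{\tY,E}_{g,\tilde\beta},
\end{equation}
with value zero if there is no such class, and extend multilinearly to~$W$. We call these the {\it $R$-invariants of $(Y,S)$ of class~$\beta$}. All inner factors in \eqref{deg} are of this kind when $\beta\neq0$.

\begin{lemma}\label{lem2}
Let $\beta\neq0$ be an effective class on~$Y$.
\begin{itemize}
\item[1)] The invariants of $Y$ of class $\beta$ reduce to the $R$-invariants of $(Y,S)$ of classes $\le\beta$.
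\item[2)] The $R$-invariants of $(Y,S)$ of class $\beta$ reduce to the invariants of $Y$ of classes $\le\beta$.
\end{itemize}
\end{lemma}

\begin{proof}
The first statement is \eqref{deg} with $\ell=0$. For the second, put
\[
\widehat R_{g,\beta}(\A\,|\,w_1,\dots,w_\ell)=\sum_{q\ge0}\frac1{q!}\,R_{g,\beta}(\A\,|\,w_1,\dots,w_\ell,\underbrace{w_0,\dots,w_0}_{q}).
\]
If $c\ge2$, then $\widehat R=R$. If $c=1$ and $w_j\in H^*(E)e_{m_j}$, only the term with $q=E\cdot\beta-\sum m_j$ can be non-zero. In both cases, an $R$-invariant with such arguments either vanishes for degree reasons or equals the corresponding value of~$\widehat R$. It is therefore enough to treat~$\widehat R$.

Fix an ample divisor $H$ on~$Y$, and let $n$ be the number of insertions in~$\A$. We use induction on the quadruple $(H\cdot\beta,\,g,\,n,\,\ell)$, ordered lexicographically. By Lemma~\ref{lem1} we can write $w_j=\Phi(u_j)$. For $u=\sum_k\delta_kz^k$ put $\tau(u)=\sum_k\tau_k(\iota_*\delta_k)$. Apply \eqref{deg} to
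\begin{equation}\label{abs}
\langle\A\,\tau(u_1)\cdots\tau(u_\ell)\rangle^Y_{g,\beta},
\end{equation}
and consider a graph $\Gamma$ in the sum.

If every inner vertex has $\sigma_*\beta_v<\beta$, all inner factors are covered by the induction hypothesis. Otherwise some inner vertex $v$ has $\sigma_*\beta_v=\beta$. All other vertices then have image class zero. By \eqref{nonzero} they are outer, and their classes are contracted by~$p$. If $g_v<g$, the induction hypothesis applies. If $g_v=g$, then $\Gamma$ is a tree and the outer vertices have genus zero, so they are all leaves. If some marking of $\A$ lies on a leaf, then $v$ carries fewer than $n$ insertions, and the induction hypothesis applies again.

In the remaining graphs $v$ carries all of~$\A$, and the marked leaves define a partition of $\{1,\dots,\ell\}$ into $\ell'$ blocks. The automorphisms of $\Gamma$ are the permutations of the unmarked leaves. Summing over the number of unmarked leaves, we see that each partition contributes a value of $\widehat R_{g,\beta}(\A\,|\cdots)$ with $\ell'$ arguments. If $\ell'<\ell$, the induction hypothesis applies. The partition into singletons contributes
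\[
\widehat R_{g,\beta}\bigl(\A\,|\,\Phi(u_1),\dots,\Phi(u_\ell)\bigr)=\widehat R_{g,\beta}(\A\,|\,w_1,\dots,w_\ell).
\]
This number is thus equal to \eqref{abs} minus terms already treated. It has the same genus and image class as~\eqref{abs}, so the conditions in \eqref{red} hold.
\end{proof}

A set $\mathcal{B}$ of effective classes is called {\it saturated} if $\beta'\le\beta\in\mathcal{B}$ implies $\beta'\in\mathcal{B}$. The effective classes on $\tY$ whose image lies in $\mathcal{B}$ then form a saturated set too; we call them the classes {\it over}~$\mathcal{B}$.

\begin{proposition}\label{prop1}
Let $c\ge2$, and let $\mathcal{B}$ be a saturated set of classes on~$Y$. Then the invariants of $Y$ with class in $\mathcal{B}$ and the invariants of $\tY$ with class over $\mathcal{B}$ reduce to each other. The coefficients are determined by the GW invariants of~$S$.
\end{proposition}

\begin{proof}
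We degenerate along $S\subset Y$ and along $E\subset\tY$. By Theorem~\ref{thmB}, the GW invariants of $E$ are determined by those of~$S$. Invariants of class zero need no argument.

By Lemma~\ref{lem2}, an invariant of $Y$ with non-zero class in $\mathcal{B}$ reduces to $R$-invariants of $(Y,S)$ with classes in~$\mathcal{B}$. Each of these is also an $R$-invariant of $(\tY,E)$, with class over~$\mathcal{B}$. By the second part of Lemma~\ref{lem2} for $E\subset\tY$, it reduces to invariants of $\tY$ with classes over~$\mathcal{B}$.

Conversely, $H^*(\tY)$ is spanned by pull-backs from $Y$ and push-forwards from~$E$. Take an invariant of $\tY$ with non-zero class over $\mathcal{B}$ and with insertions of these two kinds. Apply \eqref{deg} to $E\subset\tY$, taking for $\A$ the product of the insertions of the first kind. The inner vertices then carry only insertions pulled back from~$Y$. Their classes are non-zero by~\eqref{nonzero} and meet $E$ non-negatively, so they are not contracted by~$\sigma$. Hence the inner factors are $R$-invariants of $(Y,S)$ with classes in~$\mathcal{B}$. By Lemma~\ref{lem2} they reduce to invariants of $Y$ with classes in~$\mathcal{B}$.
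\end{proof}

\begin{remark}\label{rem1}
Let $Z$ and $Z'$ be birational smooth projective varieties of dimension~$d$. By weak factorization~\cite{AKMW} they are connected by blow-ups and blow-downs of smooth projective varieties along smooth centres of codimension at least two. Apply Proposition~\ref{prop1} to each step, taking for $\mathcal{B}$ the set of all effective classes. We find that the GW invariants of $Z$ are determined by those of $Z'$ and of finitely many varieties of dimension at most $d-2$.
\end{remark}

\begin{proposition}\label{prop2}
Let $Z\subset Y$ be a smooth prime divisor lying over~$B$, and let $\alpha$ be an effective class on $Y$ with $Z\cdot\alpha<0$. Then the invariants of $Y$ of class $\alpha$ reduce to the invariants of $Y$ of classes $\alpha'<\alpha$. The coefficients are determined by the GW invariants of~$Z$.
\end{proposition}

\begin{proof}
Contact orders are positive, so all $R$-invariants of $(Y,Z)$ of class $\alpha$ vanish. By the first part of Lemma~\ref{lem2}, the invariants of class $\alpha$ reduce to $R$-invariants of classes strictly below~$\alpha$. Now apply the second part.
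\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Take $B=\Bp(L)$. Choose an ample $\QQ$-divisor $A$ and an integer $a>0$ such that $a(L-A)$ is integral and the base locus of $|a(L-A)|$ is~$B$. By principalization of the base ideal~\cite{Hi}, there is a model $\pi:Y\to X$, obtained by blowing up centres of codimension at least two, such that
\begin{equation}\label{fixed}
a\,\pi^*(L-A)\sim M+\sum_i a_iZ_i .
\end{equation}
Here $M$ is base point free, the $a_i$ are positive, and the $Z_i$ are smooth prime divisors lying over~$B$. These choices are made once and for all.

Let $\beta\neq0$ be effective with $L\cdot\beta\le0$. The sets
\[
\mathcal{B}=\{\beta'\le\beta\},\qquad \mathcal{B}'=\{\beta'<\beta\}
\]
are saturated. Applying Proposition~\ref{prop1} to each blow-up in turn, we reduce the invariants of $X$ of class $\beta$ to invariants of $Y$ with classes over~$\mathcal{B}$.

Let $\alpha$ be an effective class on $Y$ with $\pi_*\alpha=\beta$. Since $M$ is nef, \eqref{fixed} gives
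\[
\sum_i a_i\,Z_i\cdot\alpha=a\,(L-A)\cdot\beta-M\cdot\alpha\le-a\,A\cdot\beta<0 .
\]
So $Z_i\cdot\alpha<0$ for some~$i$. By Proposition~\ref{prop2}, the invariants of class $\alpha$ reduce to those of classes $\alpha'<\alpha$. Each such $\alpha'$ either maps to $\beta$ or lies over~$\mathcal{B}'$. By induction on the degree of $\alpha$ with respect to an ample divisor on~$Y$, all invariants of $Y$ with classes over $\mathcal{B}$ reduce to those with classes over~$\mathcal{B}'$. By Proposition~\ref{prop1} again, the latter reduce to invariants of $X$ with classes in~$\mathcal{B}'$.

Thus an invariant of $X$ with $\beta\ne0$ and $L\cdot\beta\le0$ reduces to invariants of $X$ in strictly smaller classes. We repeat this for every factor with non-zero class of non-positive $L$-degree, and absorb the factors of class zero into the coefficients. The process stops, because only finitely many classes lie below~$\beta$. By \eqref{red} the result is a formula \eqref{main} with properties 1) and~2).

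Its coefficients are determined by the GW invariants of the centres of the blow-ups and of the divisors~$Z_i$. The centres have dimension at most $D-2$. If $Z_i$ is not $\pi$-exceptional, it is birational to a divisorial component of~$B$. If it is $\pi$-exceptional, it is birational to a projective bundle over one of the centres. By Remark~\ref{rem1} and Theorem~\ref{thmB} it can then be replaced by finitely many varieties of dimension at most $D-2$. This proves~3).
\end{proof}

\section{Applications}\label{section4}

We begin with a statement valid for every target.

\begin{corollary}\label{cor1}
The GW invariants of a smooth projective variety $X$ are determined by its invariants in movable classes and by the GW invariants of varieties of smaller dimension.
\end{corollary}

\begin{proof}
Suppose that $Z\cdot\beta<0$ for an effective divisor~$Z$, and let $H$ be ample. For small rational $\eta>0$ the divisor $L=Z+\eta H$ is big and $L\cdot\beta<0$. All classes $\beta_j$ in \eqref{main} are then strictly below~$\beta$, and we conclude by induction.
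\end{proof}

To go further we use a standard consequence of the dimension constraint.

\begin{lemma}\label{lem3}
Fix $g$ and $\beta\ne0$. All invariants $\langle\A\rangle^X_{g,\beta}$ are linear combinations of finitely many of them, with coefficients given by classical data. They all vanish if $v(g,\beta)<0$, and they are multiples of $N_{g,\beta}$ if $v(g,\beta)=0$.
\end{lemma}

\begin{proof}
An insertion $\tau_k(\gamma)$ with $2k+\deg\gamma\le2$ is either a multiple of $\tau_1(1)$ or has $k=0$. In the first case the dilaton equation removes it. In the second case we use
\[
\Bigl\langle\tau_0(\gamma)\prod_i\tau_{k_i}(\gamma_i)\Bigr\rangle_{g,\beta}
=\Bigl(\int_\beta\gamma\Bigr)\Bigl\langle\prod_i\tau_{k_i}(\gamma_i)\Bigr\rangle_{g,\beta}
+\sum_{i:\,k_i>0}\pm\bigl\langle\cdots\tau_{k_i-1}(\gamma\gamma_i)\cdots\bigr\rangle_{g,\beta}.
\]
This is the string equation for $\deg\gamma=0$ and the divisor equation for $\deg\gamma=2$, and the same proof applies for $\deg\gamma=1$. So we may assume that $2k_i+\deg\gamma_i\ge3$ for all~$i$. A non-zero invariant satisfies $\sum_i(2k_i+\deg\gamma_i-2)=2v(g,\beta)$, and the lemma follows.
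\end{proof}

The input from birational geometry is the following; see also~\cite{Ta} for the second part.

\begin{known}[\cite{BDPP,BBP}]\label{thmD}
Let $X$ be a smooth projective variety.
\begin{itemize}
\item[1)] If $X$ is not uniruled, then $K_X$ is pseudo-effective.
\item[2)] If $\Delta$ is an effective $\QQ$-divisor such that $(X,\Delta)$ is klt and $K_X+\Delta$ is big, then every irreducible component of $\Bp(K_X+\Delta)$ is uniruled.
\end{itemize}
\end{known}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Choose an ample $\QQ$-divisor $A$ so small that $L=K_X-A$ is big and $\Bp(L)=\Bp(K_X)$. Apply Theorem~\ref{thm1}. By Theorem~\ref{thmD} with $\Delta=0$, every $S_i$ of dimension $D-1$ is uniruled.

It remains to consider the classes with $L\cdot\beta>0$. They satisfy $K_X\cdot\beta>A\cdot\beta>0$. If $g\ge1$ or $D=3$, then $v(g,\beta)<0$ and the invariants vanish. If $g=0$ and $D\ge4$, they vanish unless
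\[
A\cdot\beta<K_X\cdot\beta\le D-3 .
\]
Only finitely many effective classes satisfy this bound, and by Lemma~\ref{lem3} finitely many invariants suffice in each. This proves~2).

For $D=3$ no invariant of $X$ is left, and each $S_i$ is a point, a curve or a uniruled surface. A uniruled surface is birational to the product of a smooth curve with~$\PP^1$. By Remark~\ref{rem1} and Theorem~\ref{thmB}, its invariants are determined by those of this curve and of a point. This proves~1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
We use induction on $\beta\neq0$. By Theorem~\ref{thmD}, every movable class satisfies $K_X\cdot\beta\ge0$. So there are three cases.

Suppose that $\beta$ is not movable and $K_X\cdot\beta\le0$. Choose an effective divisor $Z$ with $Z\cdot\beta<0$, an effective ample divisor~$H$, and a rational $\eta>0$ with $(Z+\eta H)\cdot\beta<0$. Put $\Delta=\epsilon(Z+\eta H)$, where $\epsilon>0$ is rational and so small that $(X,\Delta)$ is klt. Then $L=K_X+\Delta$ is big, because $K_X$ is pseudo-effective, and $L\cdot\beta<0$. Theorem~\ref{thm1} expresses the invariants of class $\beta$ through smaller classes and finitely many varieties~$S_i$. By Theorem~\ref{thmD}, those of dimension $D-1$ are uniruled. If $D=3$, we replace them by curves and points as in the previous proof.

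Suppose that $K_X\cdot\beta>0$. Then $v(g,\beta)<0$ unless $g=0$ and $K_X\cdot\beta\le D-3$. For $D=3$ this never happens, and for $D\ge4$ these invariants are on our list.

Suppose finally that $\beta$ is movable and $K_X\cdot\beta=0$. If $D=3$, then $v(g,\beta)=0$ for all~$g$. If $D\ge4$, then $v(1,\beta)=0$, we have $v(g,\beta)<0$ for $g\ge2$, and the genus zero invariants are on our list. Lemma~\ref{lem3} completes the proof.
\end{proof}

Property 2) of Theorem~\ref{thm1} also gives a vanishing theorem.

\begin{corollary}\label{cor2}
Let $X$ be a smooth projective threefold of general type. If some GW invariant of $X$ of class $\beta$ is non-zero, then $\beta$ is the class of an effective $1$-cycle supported in~$\Bp(K_X)$.
\end{corollary}

\begin{proof}
Invariants with $K_X\cdot\beta>0$ vanish. For the others take $L=K_X$ in~\eqref{main}. All terms with $r>0$ vanish, so a non-zero invariant requires a term with $r=0$.
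\end{proof}

\begin{example}
Let $C_1,C_2,C_3$ be hyperelliptic curves of genera $h_i\ge2$, and let $X_0$ be the quotient of their product by the diagonal hyperelliptic involution. It has ample canonical class and $\prod_i(2h_i+2)$ singular points of type $\frac12(1,1,1)$. Blowing them up gives a smooth threefold $\nu:X\to X_0$. The exceptional divisors $Z_j$ are planes with normal bundle $\OO(-2)$, and $K_X=\nu^*K_{X_0}+\frac12\sum Z_j$. Hence $\Bp(K_X)=\bigcup Z_j$.

Every effective class acquires positive virtual dimension after we add enough lines in the~$Z_j$. Nevertheless, by Corollary~\ref{cor2}, only classes contracted by $\nu$ have non-zero invariants. A connected curve in such a class lies in a single~$Z_j$. So the GW potential of $X$ is the degree zero potential of~\cite{DLYZ} plus $\prod_i(2h_i+2)$ copies of the positive degree potential of the total space of $\OO_{\PP^2}(-2)$, which is computed by torus localization.
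\end{example}

\begin{example}
Corollary~\ref{cor2} is special to dimension three. A quintic surface has ample canonical class, and $N_{6,K}=-1$ by~\cite{MP}. A septic fourfold in $\PP^5$ has ample canonical class too, and its lines give a non-zero invariant of genus zero. This is an invariant of the kind retained in the second part of Theorem~\ref{thm2}.
\end{example}

For threefolds of Kodaira dimension two, the classes left over in Theorem~\ref{thm3} lie on one ray.

\begin{corollary}\label{cor3}
Let $X$ be a smooth projective threefold of Kodaira dimension two, and let $\phi$ be the class in $X$ of a general fibre of its Iitaka fibration. All GW invariants of $X$ are determined by those of a point and of curves, and by the numbers $N_{g,\beta}$ with $\beta\in\QQ_{>0}\,\phi$.
\end{corollary}

\begin{proof}
Choose a birational morphism $\pi:Y\to X$ with $Y$ smooth and projective, on which the Iitaka fibration is a morphism $f:Y\to T$. Let $F$ be a general fibre and $A$ an ample divisor on~$T$. Let $\beta\neq0$ be movable with $K_X\cdot\beta=0$, and put $\alpha=\pi^*\beta$. By the projection formula, $\alpha$ is non-negative on effective divisors and $K_Y\cdot\alpha=0$. Some multiple of $K_Y$ is the sum of $f^*A$ and an effective divisor, so $f^*A\cdot\alpha=0$.

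Now let $G$ be a divisor on $Y$ with $G\cdot F>0$. Then $G$ is big over~$T$, so $G+kf^*A$ is big for large~$k$, and $G\cdot\alpha\ge0$. It follows that $\alpha$ is numerically proportional to~$F$. Numerical and rational homological equivalence agree for $1$-cycles, so $\beta\in\QQ_{>0}\,\phi$. The corollary now follows from Theorem~\ref{thm3}.
\end{proof}

\end{document}
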